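\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tu}{\tilde u}
\newcommand{\tv}{\tilde v}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[KP-II soliton stability]{Stability in $L^2$ of line solitons and resonant solitons of the KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The KP-II equation
$$\text{(KP)}\qquad (u_t+u_{xxx}+6uu_x)_x+3u_{yy}=0$$
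has the solitons
$$Q=2\partial_x^2\log(e^{\theta_1}+\cdots+e^{\theta_M})\,,\qquad \theta_j=\kappa_jx+\kappa_j^2y-4\kappa_j^3t+\gamma_j.$$
For $M=2$ this is the line soliton, for $M=3$ it is the resonant Y-soliton of Miles, and for larger $M$ it is a tree of line solitons. We prove that each of them is nonlinearly stable in $L^2(\R^2)$, up to slowly varying shifts of the phases. The bound depends only on the $L^2$ norm of the initial perturbation, which may be \emph{arbitrarily large}. When this norm is small, the solution converges locally to exact solitons, uniformly along its crests. The proof has parallels with the scheme of Holmer \& Zhang \cite{HZ} for the Benjamin-Ono equation. We pass to a dual problem that contains no soliton, and we control the modulation by \emph{local virial} estimates, one in the variable $t$ and one in the variable $y$.
\end{abstract}

\maketitle

\section{Introduction}

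The Kadomtsev-Petviashvili II equation, for a real function $u(t,x,y)$, is
$$\text{(KP)}\qquad u_t+u_{xxx}+6uu_x+3v_y=0\,,\qquad v_x=u_y.$$
It was derived in \cite{KP} to describe long waves with weak transverse variation. It is completely integrable, it conserves the $L^2$ norm, and it is invariant under $y\mapsto-y$ and under $(t,x)\mapsto(-t,-x)$. Bourgain \cite{B} proved global well-posedness in $H^s(\R^2)$ for $s\geq0$, and Molinet, Saut \& Tzvetkov \cite{MST} did the same on the background of a line soliton. De Bouard \& Martel \cite{dBM} used virial identities to rule out localized solitons.

The solitons of (KP) are instead concentrated along lines. Fix $M\geq2$, real numbers $\kappa_1<\cdots<\kappa_M$ and $\gamma_1,\ldots,\gamma_M$, and set
$$\theta_j=\kappa_jx+\kappa_j^2y-4\kappa_j^3t+\gamma_j\,,\qquad \tau=\sum_je^{\theta_j}\,,\qquad Q=2\partial_x^2\log\tau.$$
Then $Q$ solves (KP). It can be written as $Q=\cQ(\theta)$, where for $\Theta\in\R^M$
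\begin{equation}
\label{E:profile}
\cQ(\Theta)=2\sum_{i<j}(\kappa_j-\kappa_i)^2p_i(\Theta)p_j(\Theta)\,,\qquad p_j(\Theta)=\frac{e^{\Theta_j}}{\sum_ke^{\Theta_k}}.
\end{equation}
The crests of $Q$ lie on the lines $\theta_i=\theta_j$. They form a tree, with one ray going to $y=+\infty$ and $M-1$ rays going to $y=-\infty$. When $M=2$ and $\kappa_2=-\kappa_1=\kappa$, we get a translate of the line soliton $2\kappa^2\sech^2(\kappa(x-4\kappa^2t))$. When $M=3$ we get the Y-soliton of Miles \cite{Miles}, which models Mach reflection in shallow water. See Chakravarty \& Kodama \cite{CK} for the general classification.

We are concerned with the nonlinear stability of $Q$. For perturbations that are periodic in $y$, Mizumachi \& Tzvetkov \cite{MT} proved that the line soliton is stable in $L^2$. On $\R^2$ a phase shift spreads along the crest, so the position of the soliton must be allowed to depend on $y$. In this sense Mizumachi \cite{M1,M2} proved stability and asymptotic stability of the line soliton, for perturbations that are small in norms involving a spatial weight, or both positive and negative powers of $\partial_x$. Pompili \cite{P} reached $L^2$ regularity for small perturbations in a weighted space, subject to a condition of codimension one. For solitons with several crests, Mizumachi has proved linear stability of elastic two-line solitons \cite{M3} and, very recently, spectral stability of Y-solitons \cite{M4}. Wu \cite{Wu} obtained an $L^\infty$ stability theorem by inverse scattering, for perturbations that are small in weighted norms. To our knowledge, two questions have remained open: whether the line soliton is stable under general perturbations in $L^2(\R^2)$, and whether resonant solitons are nonlinearly stable in $L^2$ and asymptotically stable. We answer both for the solitons $Q$.

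Write $X=(x,y)$, and let
$$\cX=\{\,\eps\in H^\infty(\R^2)\;|\;\eps_y=\nu_x\text{ for some }\nu\in H^\infty(\R^2)\,\}.$$
This space is dense in $L^2(\R^2)$. Throughout, implicit constants depend only on $Q$ unless we say otherwise.

\begin{theorem}[stability in $L^2$]
\label{T:main}
Let $\eps_0\in\cX$ and $\delta=\|\eps_0\|_{L^2}$. Then (KP) has a unique solution $u$ with $u-Q\in C(\R;\cX)$ and $u(0)=Q(0)+\eps_0$. There are $C^1$ phases $\Theta_j(t,X)$ such that the phase shifts
$$\xi_{ij}=(\Theta_j-\Theta_i)-(\theta_j-\theta_i)$$
satisfy, for all $t\in\R$ and $i<j$,
\begin{equation}
\label{E:main}
\|u(t)-\cQ(\Theta(t))\|_{L^2}+\big\|\sech\big(\tfrac12(\Theta_j-\Theta_i)\big)\nabla_X\xi_{ij}(t)\big\|_{L^2}\lesssim\delta+\delta^3
\end{equation}
and
\begin{equation}
\label{E:shift}
\begin{aligned}
|\xi_{ij}(t,X)-\xi_{ij}(t,X')|&\lesssim(\delta+\delta^2)\la X-X'\ra^{1/2},\\
|\xi_{ij}(t,0)-\xi_{ij}(0,0)|&\lesssim(\delta+\delta^3)\la t\ra^{1/2}.
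\end{aligned}
\end{equation}
If $\delta$ is small, then also $|\xi_{ij}(0,0)|\lesssim\delta$.
\end{theorem}

The second term of \eqref{E:main} says that the gradient of the phase shift is square integrable along the crests. For the line soliton this takes a familiar form, and no smoothness is needed.

\begin{theorem}[the line soliton]
\label{T:line}
Let $\kappa>0$ and $S(x)=2\kappa^2\sech^2(\kappa x)$. Let $\eps_0$ be any real function in $L^2(\R^2)$, let $\delta=\|\eps_0\|_{L^2}$, and let $u$ be the solution of (KP) with data $S+\eps_0$ constructed in \cite{MST}. Then for each $t\in\R$ there is a function $x_0(t,\cdot)$ with
$$\|u(t,x,y)-S(x-x_0(t,y))\|_{L^2(\R^2)}+\|\partial_yx_0(t,y)\|_{L^2(\R)}\lesssim\delta+\delta^4.$$
\end{theorem}

To state the convergence result, let $\beta=\frac14\min_j(\kappa_{j+1}-\kappa_j)^2$, and define the half-planes and the crest region
\begin{align*}
H_k(t)&=\{\,X\;|\;x+2ky>(12k^2+3\beta)t\,\},\\
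\Gamma_R(t)&=\{\,X\;|\;|\Theta_j-\Theta_i|(t,X)\leq R\text{ for some }i\neq j\,\}.
\end{align*}
Let $c(t,X)\in\R^M$ be the mean of $\Theta(t)-\theta(t)$ over the disc $B_1(X)$. For each constant $c\in\R^M$, the function $\cQ(\theta+c)$ is an exact soliton with the original parameters $\kappa_j$.

\begin{theorem}[asymptotic stability]
\label{T:asymp}
There exists $\delta_0>0$ such that, if $\delta\leq\delta_0$ in Theorem \ref{T:main}, then for every $R\geq1$ and $k\in\R$,
$$\lim_{t\to+\infty}\ \sup_{X\in\Gamma_R(t)\cup H_k(t)}\big\|u(t)-\cQ\big(\theta(t)+c(t,X)\big)\big\|_{L^2(B_R(X))}=0.$$
\end{theorem}

The two reflection symmetries give the same results for inverted trees and for $t\to-\infty$. We do not treat solitons whose crests cross, such as the X-shaped two-line solitons. Theorem \ref{T:main} is stated for the dense class $\cX$ because we know of no $L^2$ Cauchy theory on the background $Q$ when $M\geq3$.

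Our use of local virial estimates parallels that of Holmer \& Zhang \cite{HZ}. They convert the remainder into a dual unknown for which a virial computation has a sign, and then recover the remainder from it. The resulting estimate is local in space and square integrable in the evolution variable, and it controls the soliton parameters better than the energy bound does. We work with a nonlinear transformation, and with $y$ as a second evolution variable.

In \S\ref{S:notation} we recall the Lax pair and the Miura transformation, and \S\ref{S:parabolic} contains two parabolic estimates. In \S\ref{S:dual} we solve a Burgers equation from $y=+\infty$ downward. This removes the soliton and leaves a solution $\tu$ of (KP), and the sign $Q\geq0$ gives $\|\tu\|_{L^2}\leq\delta$. In \S\ref{S:phases} we solve $M$ Burgers equations from $y=-\infty$ upward, and obtain the exact formula
$$u=\tu+2\partial_x^2\log\sum_je^{\Theta_j}.$$
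The energy estimate bounds $\partial_x\Theta_j-\kappa_j$ only in $L^\infty_yL^2_x$, which is not enough because the crests have infinite length. The first local virial inequality of \S\ref{S:virial} improves this to an $L^2$ bound along the crests. The second shows that $\tu$ moves away from the crests. Theorems \ref{T:main} and \ref{T:asymp} are proved in \S\ref{S:application}, and Theorem \ref{T:line} in \S\ref{S:line}.

The passage to a dual problem goes back to Martel \cite{Martel} and Kenig \& Martel \cite{KM}. The use of the Miura transformation for $L^2$ stability is due to Merle \& Vega \cite{MV}, and for (KP) to \cite{MT}. Pompili \cite{P} treated the transformation on $\R^2$ as a forced Burgers equation, and added line and tree solitons by superposing positive solutions of the heat equation. His codimension one condition comes from requiring $\tu$ to lie in a scale-critical space, whereas we only ask that $\tu\in L^2$. Our virial inequality in $y$ is related to the $L^2$ theory of viscous shocks of Kang \& Vasseur \cite{KV}. The one in $t$ is the monotonicity formula of \cite{dBM}, which we reprove in the form we need.

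\section{Notation and basic computations}
\label{S:notation}

Norms without a subscripted variable are taken over $\R^2$, and $\partial^\alpha$ is a derivative in $X$. We write $C_b^\infty$ for the functions that are bounded together with all derivatives in $X$. Let $p_j^0=p_j(\theta)$ and $m_0=\partial_x\log\tau=\sum_j\kappa_jp_j^0$. Differentiating \eqref{E:profile}, we find
\begin{equation}
\label{E:Qfacts}
Q=2\partial_xm_0>0\,,\qquad |\partial^\alpha Q|\lesssim_\alpha Q\,,\qquad |Dp_j^0|\lesssim_D\sum_{i\neq j}p_i^0p_j^0,
\end{equation}
where $D$ is any derivative in $(t,X)$ of positive order. For arbitrary smooth phases, with $p_j=p_j(\Theta)$,
\begin{equation}
\label{E:variance}
\partial_x^2\log\sum_je^{\Theta_j}=\sum_jp_j\partial_x^2\Theta_j+\sum_{i<j}p_ip_j(\partial_x\Theta_j-\partial_x\Theta_i)^2.
\end{equation}

For a pair $(u,v)$ with $v_x=u_y$, the Lax operators are
$$\cL_u^\pm=\mp\partial_y+\partial_x^2+u\,,\qquad \cM_u^\pm=\partial_t+4\partial_x^3+6u\partial_x+3u_x\pm3v.$$
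Their commutator is a multiplication operator:
\begin{equation}
\label{E:lax}
[\cM_u^\pm,\cL_u^\pm]=u_t+u_{xxx}+6uu_x+3v_y.
\end{equation}
We also set
$$\cT(m,u,v)=4(m_{xx}+3mm_x+m^3)+6um+3u_x+3v.$$

\begin{lemma}[Miura transformation]
\label{L:miura}
Let $g=e^G$, $m=G_x$ and $u=G_y+m_x-m^2$, and suppose $v_x=u_y$. Put $\tu=u-2m_x$ and $\tv=v-2m_y$. Then $\cL_u^-g^{-1}=0$, $\cL_{\tu}^+g=0$, and
$$-g\,\cM_u^-g^{-1}=g^{-1}\cM_{\tu}^+g=G_t+\cT(m,\tu,\tv).$$
\end{lemma}

\begin{proof}
The first two identities and the last equality follow by expanding the derivatives of $e^{\pm G}$. In the same way,
$$-g\,\cM_u^-g^{-1}=G_t+4(m_{xx}-3mm_x+m^3)+6um-3u_x+3v.$$
Subtracting this from $G_t+\cT(m,\tu,\tv)$ leaves
$$24mm_x+6(\tu-u)m+3(\tu+u)_x+3(\tv-v).$$
This vanishes, since $\tu+u=2(G_y-m^2)$.
\end{proof}

Taking $g=\tau$, $u=Q$ and $v=2\partial_ym_0$ gives $\tu=\tv=0$. Hence $\cL_Q^-\tau^{-1}=\cM_Q^-\tau^{-1}=0$. We look for solutions of (KP) in the form $u=Q+\eps$, $v=2\partial_ym_0+\nu$, so that
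\begin{equation}
\label{E:eps}
\eps_t+\eps_{xxx}+3\nu_y+3\partial_x(\eps^2+2Q\eps)=0\,,\qquad\nu_x=\eps_y.
\end{equation}

\begin{lemma}[local theory]
\label{L:local}
For $\eps_0\in\cX$, equation \eqref{E:eps} has a unique solution on a maximal open interval $I\ni0$, with $\eps\in C^1(I;H^\infty)$ and $\nu\in C(I;H^\infty)$. If an endpoint of $I$ is finite, then $\|\eps(t)\|_{W^{1,\infty}}$ is unbounded near it.
\end{lemma}

\begin{proof}
The group $U(t)$ generated by $-\partial_x^3-3\partial_x^{-1}\partial_y^2$ is unitary on each $H^s$, and $Q\in C_b^\infty$ uniformly in $t$. Thus the classical energy method applies (see \cite{IN} for $Q=0$). It rests on the inequality
$$\Big|\frac{d}{dt}\|\eps\|_{H^s}^2\Big|\lesssim_s(1+\|\eps\|_{W^{1,\infty}})\|\eps\|_{H^s}^2\,,\qquad s\geq3,$$
and on the corresponding $L^2$ inequality for differences. It gives existence and uniqueness in $C(I;H^\infty)$ and the continuation criterion. Finally,
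$$\nu(t)=U(t)\nu_0-3\int_0^tU(t-s)\partial_y(\eps^2+2Q\eps)\,ds$$
lies in $C(I;H^\infty)$, and then so does $\eps_t$.
\end{proof}

\section{Parabolic estimates}
\label{S:parabolic}

We will meet several equations of the form
\begin{equation}
\label{E:par}
\pm f_y=f_{xx}+bf_x+cf+E\,,\qquad b,c\in C_b^\infty.
\end{equation}
We use the maximum principle for solutions with at most exponential growth in $x$. We also use the interior estimate on concentric discs,
\begin{equation}
\label{E:interior}
\|f\|_{H^s(B_1)}\lesssim_{s,b,c}\|f\|_{L^2(B_2)}+\|E\|_{H^{2s}(B_2)}.
\end{equation}

\begin{lemma}[regularity of logarithms]
\label{L:reg}
Let $f>0$ be a smooth solution of \eqref{E:par} with $E=0$ on $|y-y_0|\leq3$, and suppose that $\|\partial_x\log f\|_{L_y^\infty L_x^2}\leq a$ there. Then $|\partial^\alpha\log f(x,y_0)|\leq C_\alpha$ for $|\alpha|\geq1$, where $C_\alpha$ depends only on $a$ and on bounds for $b$, $c$ and their derivatives.
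\end{lemma}

\begin{proof}
Take the sign $+$, translate so that the point in question is $(0,3)$, and normalize $f(0,0)=1$. Then $|\log f(x,0)|\leq a(1+|x|)$. For large $C$, the function $(2e^{a+Cy}\cosh ax)^{\pm1}$ is a supersolution for the exponent $+1$ and a subsolution for the exponent $-1$. So $f$ is bounded above and below on $B_2(0,3)$, and \eqref{E:interior} applies.
\end{proof}

\begin{lemma}[oscillation bound]
\label{L:osc}
Suppose that, on the plane or on a horizontal half-plane,
$$\|f_x\|_{L_y^\infty L_x^2}\lesssim a\,,\qquad |f_y|\lesssim|f_x|+f_x^2+|E|\,,\qquad\|E\|_{L^2}\lesssim a.$$
Then $|f(X)-f(X')|\lesssim(a+a^2)\la X-X'\ra^{1/2}$.
\end{lemma}

\begin{proof}
Let $L=\la X-X'\ra$. Let $\bar f(y)$ be the mean of $f(\cdot,y)$ over an interval of length $L$ that contains $x$ and $x'$. On this interval $|f-\bar f|\lesssim aL^{1/2}$. By Cauchy-Schwarz, $|\bar f(y)-\bar f(y')|\lesssim aL^{1/2}+a^2+a$.
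\end{proof}

\section{The dual problem}
\label{S:dual}

In this section and the next, $u=Q+\eps$ is the solution given by Lemma \ref{L:local} and $\delta=\|\eps_0\|_{L^2}$. In these two sections, a bound is called \emph{qualitative} if it is uniform on compact subintervals of $I$ but may depend on $u$.

\begin{proposition}[removal of the soliton]
\label{P:dual}
There is a function $\varphi\in C^1(I\times\R^2)$, smooth in $X$, such that
$$g=\tau e^\varphi\,,\qquad w=\varphi_x\,,\qquad\tu=\eps-2w_x\,,\qquad\tv=\nu-2w_y$$
have the following properties.
\begin{enumerate}
\item $\cL_{\tu}^+g=\cM_{\tu}^+g=0$, and $(\tu,\tv)$ solves (KP).
\item There are qualitative bounds for $w$ in $C_b^\infty\cap L_y^\infty L_x^2$, for $\tu$ and $\tv$ in $H^\infty$, and for $\la X\ra^{-1/2}\varphi$ in $L^\infty$.
\item The limit $\ell=\lim_{y\to-\infty}\|w(t,\cdot,y)\|_{L_x^2}^2$ exists and is independent of $t$. For all $t\in I$,
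\begin{equation}
\label{E:dual}
\|\tu(t)\|_{L^2}^2+2\ell\leq\delta^2.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the energy identity.} For each $t$, let $h^n$ solve
$$-h_y=h_{xx}-2m_0h_x+\eps h\quad\text{for }y<n\,,\qquad h(t,x,n)=1.$$
This is the equation $\cL_u^-(h/\tau)=0$. On bounded $y$-intervals, $h^n$ is bounded above and below, $h^n-1\in H_x^\infty$, and $h^n$ is $C^1$ in $t$ with values in $C_b^\infty$. Put $\varphi^n=-\log h^n+\log h^n(0,0,0)$, and define $g^n,w^n,\tu^n,\tv^n$ from $\varphi^n$ as in the statement. Lemma \ref{L:miura} applies to $g^n$. Dropping the index $n$, we have
\begin{align}
\label{E:phi}
\varphi_y&=\eps-w_x+2m_0w+w^2,\\
\label{E:w}
w_y&=-w_{xx}+2(m_0+w)w_x+Qw+\eps_x.
\end{align}
Multiply \eqref{E:w} by $4w$ and integrate in $x$. Since $\tu^2-\eps^2=4w_x^2-4\eps w_x$, the result is
\begin{equation}
\label{E:energy}
2\frac{d}{dy}\int w^2\,dx=\int(\tu^2-\eps^2+2Qw^2)\,dx.
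\end{equation}
As $w^n=0$ at $y=n$, it follows that for $y<n$,
\begin{equation}
\label{E:energy2}
2\|w^n(y)\|_{L_x^2}^2+\int_y^n\!\!\int\big((\tu^n)^2+2Q(w^n)^2\big)\leq\|\eps(t)\|_{L^2}^2.
\end{equation}
By Lemma \ref{L:reg}, the derivatives $\partial^\alpha\varphi^n$ with $|\alpha|\geq1$ obey qualitative bounds on $y\leq n-3$, uniformly in $n$.

\emph{Step 2: the time equation.} Let $\psi^n=h^n/\tau$ and $\rho^n=\cM_u^-\psi^n/\psi^n$. By \eqref{E:lax}, both $\psi^n$ and $\cM_u^-\psi^n$ are annihilated by $\cL_u^-$. Their quotient therefore solves
$$-\rho_y=\rho_{xx}+2(\partial_x\log\psi^n)\rho_x.$$
At $y=n$ we have $\psi^n=\tau^{-1}$ for all $(t,x)$, so there
$$\rho^n=\tau(\cM_u^--\cM_Q^-)\tau^{-1}=-6m_0\eps+3\eps_x-3\nu.$$
This tends to zero as $n\to\infty$, uniformly in $x$ and locally uniformly in $t$. By the maximum principle, $\sup_{y\leq n}|\rho^n|\to0$ as well. Lemma \ref{L:miura} gives
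$$\partial_t\varphi^n=-\rho^n-\cT(m_0+w^n,\tu^n,\tv^n)+\cT(m_0,0,0).$$
Hence a subsequence of $\varphi^n$ converges locally uniformly on $I\times\R^2$, together with $\partial_t\varphi^n$ and all derivatives in $X$. The limit $\varphi$ satisfies \eqref{E:phi}, \eqref{E:w} and $\cL_{\tu}^+g=\cM_{\tu}^+g=0$. By \eqref{E:lax}, $(\tu,\tv)$ solves (KP). By Fatou's lemma, for every $y$,
\begin{equation}
\label{E:energy3}
2\|w(y)\|_{L_x^2}^2+\int_y^\infty\!\!\int(\tu^2+2Qw^2)\leq\|\eps(t)\|_{L^2}^2.
\end{equation}

\emph{Step 3: regularity.} Step 1 gives $w\in C_b^\infty$, and Lemma \ref{L:osc} applied to \eqref{E:phi} gives the bound on $\varphi$. By \eqref{E:energy3}, $Qw\in L^2$ and $w_x=\frac12(\eps-\tu)\in L^2$. By \eqref{E:Qfacts}, $Q$ is comparable to a constant on each disc of radius 2. Applying \eqref{E:interior} to \eqref{E:w} and summing over discs, we get $Q\,\partial^\alpha w\in L^2$ for all $\alpha$. Now $\zeta=w_x$ solves
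$$\zeta_y=-\zeta_{xx}+2(m_0+w)\zeta_x+2(Q+\zeta)\zeta+Q_xw+\eps_{xx},$$
and the last two terms lie in $H^\infty$. So $w_x\in H^\infty$ by \eqref{E:interior}, and then $w_y\in H^\infty$ by \eqref{E:w}. This proves (2).

\emph{Step 4: conservation.} Since $(\tu,\tv)$ is an $H^\infty$ solution of (KP), $\|\tu(t)\|_{L^2}$ is constant. The identity \eqref{E:energy} holds for $w$, and its right side is integrable in $y$. Thus the limit $\ell(t)$ exists. The time equation has the form
$$-\varphi_t=4(3m_0^2w+3m_0w^2+w^3)+J,$$
where
$$J=4w_{xx}+12(m_0+w)w_x+6Qw+6(m_0+w)\tu+3\tu_x+3\tv$$
is qualitatively bounded in $H^\infty$. Therefore
$$\partial_t\int w^2\,dx=-2\int w_x\varphi_t\,dx=2\int w_xJ\,dx-\int Q(12m_0w^2+4w^3)\,dx.$$
The right side is qualitatively bounded in $L_y^1$. So $\|w(t,\cdot,y)\|_{L_x^2}^2-\|w(0,\cdot,y)\|_{L_x^2}^2$ is integrable in $y$, which forces $\ell(t)=\ell(0)$. Letting $y\to-\infty$ in \eqref{E:energy3} at $t=0$ gives \eqref{E:dual}.
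\end{proof}

\section{Recovery of the phases}
\label{S:phases}

We now split $g$ into $M$ positive solutions. Unlike $w$, which we compare with the unmodulated soliton, these will satisfy bounds that are uniform in $t$.

\begin{proposition}[splitting]
\label{P:split}
There are functions $\Theta_j\in C^1(I\times\R^2)$, smooth in $X$, such that
$$g=\sum_je^{\Theta_j}\,,\qquad\cL_{\tu}^+e^{\Theta_j}=\cM_{\tu}^+e^{\Theta_j}=0\,,\qquad\partial_x\Theta_1\leq\cdots\leq\partial_x\Theta_M.$$
For all $t\in I$, the functions $w_j=\partial_x\Theta_j-\kappa_j$ satisfy
\begin{equation}
\label{E:wj}
\|w_j\|_{L_y^\infty L_x^2}\leq\delta\,,\qquad\|\partial_xw_j\|_{L^2}\leq\delta.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: approximation.} Let $m=g_x/g=m_0+w$. By the time equation for $g$, the function $m$ is $C^1$ in $t$ with values in $C_b^\infty$. Let $p_j^n$ be the bounded solution of
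$$p_y=p_{xx}+2mp_x\quad\text{for }y>-n\,,\qquad p(t,x,-n)=p_j^0(t,x,-n).$$
Then $0<p_j^n<1$ and $\sum_jp_j^n=1$, and $g_j^n=p_j^ng$ solves $\cL_{\tu}^+g_j^n=0$. The function $z=\partial_x\log g_j^n-\kappa_j$ solves
\begin{equation}
\label{E:burgers}
z_y=z_{xx}+2(\kappa_j+z)z_x+\tu_x.
\end{equation}
At $y=-n$ we have $g_j^n=e^{\theta_j+\varphi}$, so $z=w$ there. By the Cole-Hopf transformation and uniqueness for the linear equation, $z$ is the $H_x^\infty$ solution of \eqref{E:burgers} with this initial value. Multiplying \eqref{E:burgers} by $4z$ and integrating,
\begin{equation}
\label{E:energy4}
2\|z(y)\|_{L_x^2}^2+\int_{-n}^y\!\int(\tu+2z_x)^2=2\|w(-n)\|_{L_x^2}^2+\int_{-n}^y\!\int\tu^2.
\end{equation}
By \eqref{E:dual}, the right side is at most $\delta^2+o(1)$ as $n\to\infty$. For $i<j$, the function $\partial_x\log(g_j^n/g_i^n)$ solves a homogeneous linear parabolic equation with initial value $\kappa_j-\kappa_i$, so it is positive.

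\emph{Step 2: the time equation.} Let $r_j^n=\cM_{\tu}^+g_j^n=[\cM_{\tu}^+,p_j^n]g$. By \eqref{E:lax}, $\cL_{\tu}^+r_j^n=0$. We claim that $r_j^n\to0$ locally uniformly on $I\times\R^2$. Note that $\tau p_i^0p_j^0\leq e^{(\theta_i+\theta_j)/2}$. So \eqref{E:Qfacts} and the bound on $\varphi$ give, for each $\eta\in(0,1)$,
$$|r_j^n(x,-n)|\leq C_\eta e^{\eta n}\cosh(\eta x)\sum_{i\neq j}e^{k_{ij}x-(k_{ij}^2+d_{ij}^2)n},$$
where $k_{ij}=\frac12(\kappa_i+\kappa_j)$, $d_{ij}=\frac12(\kappa_j-\kappa_i)$, and $C_\eta$ is qualitative. By the maximum principle,
$$|r_j^n(y)|\leq\exp\Big(\int_{-n}^y\|\tu\|_{L_x^\infty}\,dy'\Big)\,e^{(y+n)\partial_x^2}|r_j^n(-n)|.$$
The integral in the exponent is $O((y+n)^{1/2})$, because $\tu\in L_y^2L_x^\infty$. The heat flow multiplies $e^{(k\pm\eta)x}$ by $e^{(k\pm\eta)^2(y+n)}$. Since $d_{ij}^2\geq\beta$, on a compact set we get
$$|r_j^n|\leq C_\eta\exp(-\beta n+C\eta n+C\sqrt n),$$
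with $C$ independent of $\eta$. Taking $\eta$ small proves the claim.

\emph{Step 3: passage to the limit.} By \eqref{E:interior} and Step 2, a subsequence of $g_j^n$ converges locally uniformly, together with $\partial_tg_j^n$ and all derivatives in $X$. The limits $g_j\geq0$ have sum $g$ and solve both Lax equations.

Fix $t$. The function $f=\log g_j^n-\theta_j$ satisfies $f_x=z$ and $f_y=z_x+2\kappa_jz+z^2+\tu$. By \eqref{E:energy4}, Lemma \ref{L:osc} applies to it uniformly in $n$. So either $g_j(t)\equiv0$, or $g_j(t)>0$ and $\log g_j=\theta_j+O(\la X\ra^{1/2})$. On the ray $X=s(2\kappa_j,-1)$, $s\to+\infty$, we have
$$\theta_j-\theta_i=(\kappa_j-\kappa_i)^2s+O(1)\,,\qquad\log g=\theta_j+O(s^{1/2}).$$
The functions $g_i$ with $i\neq j$ are thus $o(g)$ on this ray, and $g_j(t)\equiv0$ is impossible.

Put $\Theta_j=\log g_j$. By \eqref{E:energy4} and Fatou's lemma, $2\|w_j\|_{L_y^\infty L_x^2}^2\leq\delta^2$ and $\|\tu+2\partial_xw_j\|_{L^2}\leq\delta$. Together with $\|\tu\|_{L^2}\leq\delta$, this gives \eqref{E:wj}.
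\end{proof}

With $m_j=\kappa_j+w_j$, the two Lax equations read
\begin{equation}
\label{E:Theta}
\partial_y\Theta_j=\partial_xm_j+m_j^2+\tu\,,\qquad\partial_t\Theta_j=-\cT(m_j,\tu,\tv).
\end{equation}
Since $u=\tu+2\partial_x^2\log g$, formulas \eqref{E:profile} and \eqref{E:variance} give
\begin{equation}
\label{E:rep}
u-\cQ(\Theta)=\tu+2\sum_jp_j\partial_xw_j+2\sum_{i<j}p_ip_j\big[(m_j-m_i)^2-(\kappa_j-\kappa_i)^2\big].
\end{equation}

\begin{corollary}[global existence]
\label{C:global}
$I=\R$.
\end{corollary}

\begin{proof}
By \cite{B}, the solution of (KP) with data $\tu(0)\in H^\infty$ belongs to $C(\R;H^\infty)$. It agrees with $\tu$ on $I$, by the $L^2$ energy inequality for differences. So $\tu$ is bounded in $C_b^\infty$ on each bounded subset of $I$. By \eqref{E:wj} and Lemma \ref{L:reg}, applied to $e^{\Theta_j-\theta_j}$, the same is true of each $w_j$. By \eqref{E:rep}, $\|u\|_{W^{1,\infty}}$ is bounded on bounded subsets of $I$, and Lemma \ref{L:local} concludes the proof.
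\end{proof}

\section{The local virial inequalities}
\label{S:virial}

The first inequality treats $y$ as the evolution variable. By \eqref{E:burgers}, $w_j$ is transported with velocity $dx/dy\approx-2\kappa_j$, while the crest $\Theta_i=\Theta_j$ has slope close to $-(\kappa_i+\kappa_j)$. These differ, so $w_j$ crosses the crest transversally. To exploit this for large data we use a weight built from the phases themselves. Let
$$F(s)=(1+e^{-s})^{-1}\,,\qquad F'(s)=\tfrac14\sech^2(s/2).$$

\begin{proposition}[local virial estimate in $y$]
\label{P:virial-y}
Let $i<j$, $\sigma=\Theta_j-\Theta_i$ and $W=|w_i|+|w_j|$. For all $t\in\R$,
\begin{gather}
\label{E:width}
\sup_y\int F'(\sigma)\,dx\lesssim1+\delta^2,\\
\label{E:virial-y}
\iint F'(\sigma)(W^2+W^4)\,dx\,dy\lesssim\delta^2+\delta^6.
\end{gather}
\end{proposition}

\begin{proof}
Write $F'=F'(\sigma)$ and $d=\kappa_j-\kappa_i$, so that $\sigma_x=d+w_j-w_i$. By \eqref{E:wj}, $\sigma=dx+O(\la x\ra^{1/2})$ for fixed $y$. Hence $\int F'\,dx$ is finite and $\int F'\sigma_x\,dx=1$. It follows that
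$$d\int F'\,dx\leq1+2\delta\Big(\int F'\,dx\Big)^{1/2},$$
which gives \eqref{E:width}. Next, $\|w_j\|_{L_x^\infty}^2\leq\|w_j\|_{L_x^2}\|\partial_xw_j\|_{L_x^2}$, so
\begin{equation}
\label{E:L4}
\int\|W\|_{L_x^\infty}^4\,dy\lesssim\delta^4\,,\qquad\iint F'W^4\lesssim\delta^4+\delta^6.
\end{equation}

It remains to bound the quadratic term. Let $z=w_j$. It solves \eqref{E:burgers}, and by \eqref{E:interior} it lies in $H^\infty$ on every horizontal strip. With $\omega=F(\sigma)$, integration by parts gives
$$\frac{d}{dy}\int\omega z^2=\int(\omega_y-2\kappa_j\omega_x)z^2-\frac43\int\omega_xz^3-2\int(\omega z)_x(z_x+\tu).$$
By \eqref{E:Theta}, $\sigma_y=\sigma_{xx}+(m_i+m_j)\sigma_x$. Also $m_i+m_j-2\kappa_j=-\sigma_x+2z$. Substituting,
\begin{equation}
\label{E:virial-id}
\begin{aligned}
\frac{d}{dy}\int\omega z^2={}&-\int F'\sigma_x^2z^2+\int F'\big(\sigma_{xx}z^2+\tfrac23\sigma_xz^3\big)\\
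&-2\int(\omega z_x+F'\sigma_xz)(z_x+\tu).
\end{aligned}
\end{equation}
Let $B=\int F'\sigma_x^2z^2\,dx$. By Young's inequality, the last two integrals are together at most
$$\tfrac12B+C\int\big(F'W^4+\sigma_{xx}^2+z_x^2+\tu^2\big)\,dx$$
in absolute value. We integrate in $y$ and use $0\leq\int\omega z^2\,dx\leq\delta^2$, \eqref{E:wj} and \eqref{E:L4}. This gives $\int B\,dy\lesssim\delta^2+\delta^6$. Since $d^2z^2\leq2\sigma_x^2z^2+2W^4$, we obtain the bound for $\iint F'w_j^2$.

For $z=w_i$ we have $m_i+m_j-2\kappa_i=\sigma_x+2z$. Thus \eqref{E:virial-id} holds with the sign of its first term on the right reversed, and the same argument applies.
\end{proof}

The second inequality concerns the dual solution as a function of $t$. Let $\phi(s)=\frac\pi2+\arctan(s/A)$, where $A\geq1$ is fixed so that $4A^{-2}\leq\beta$. Then $|\phi''|\leq\phi'$ and $|\phi'''|\leq\frac12\beta\phi'$.

\begin{proposition}[local virial estimate in $t$]
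\label{P:virial-t}
There exist $\delta_0,c_0>0$ such that the following holds if $\delta\leq\delta_0$. For all $k,a\in\R$ and $T>0$, with $\phi$ evaluated at $x+2ky-(12k^2+\beta)t-a$,
\begin{equation}
\label{E:virial-t}
\int\phi\,\tu^2\Big|_{t=T}+c_0\int_0^TN(t)\,dt\leq\int\phi\,\tu^2\Big|_{t=0},
\end{equation}
where $N=\int\phi'\big(\tu^2+\tu_x^2+(\tv-2k\tu)^2\big)\,dX$. In particular, for each $k$,
\begin{equation}
\label{E:decay}
\lim_{T\to+\infty}\int_{x+2ky>(12k^2+2\beta)T}\tu(T)^2\,dX=0.
\end{equation}
\end{proposition}

\begin{proof}
Using (KP) and $-6\tu\tv_y=-6(\tu\tv)_y+3(\tv^2)_x$, we compute
$$\frac{d}{dt}\int\phi\,\tu^2=-\int\phi'\big(3\tu_x^2+3(\tv-2k\tu)^2+\beta\tu^2-4\tu^3\big)+\int\phi'''\tu^2.$$
The last term is absorbed by the choice of $A$. For the cubic term, put $f=(\phi')^{1/2}\tu$. Sobolev embedding in $x$ gives $\|f\|_{L_y^2L_x^\infty}^2\lesssim N$. Moreover,
$$\partial_y\int f^2\,dx=-2\int(\phi'\tu)_x(\tv-2k\tu)\,dx,$$
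so $\|f\|_{L_y^\infty L_x^2}^2\lesssim N$. Hence $\|f\|_{L^4}^2\lesssim N$, and
$$\int\phi'|\tu|^3\leq\|\tu\|_{L^2}\|f\|_{L^4}^2\lesssim\delta N.$$
This proves \eqref{E:virial-t} for small $\delta$. Now take $a=\beta T$. The right side of \eqref{E:virial-t} tends to zero by dominated convergence, which gives \eqref{E:decay}.
\end{proof}

\section{Application of the local virial inequalities to (KP)}
\label{S:application}

\begin{proof}[Proof of Theorem \ref{T:main}]
Existence and uniqueness follow from Lemma \ref{L:local} and Corollary \ref{C:global}. In the notation of Proposition \ref{P:virial-y}, we have $p_ip_j\leq F'(\sigma)$, and the bracket in \eqref{E:rep} is $O(W+W^2)$. By \eqref{E:Theta},
$$|\nabla_X\xi_{ij}|\lesssim W+W^2+|\partial_xw_i|+|\partial_xw_j|.$$
So \eqref{E:main} follows from \eqref{E:rep}, \eqref{E:dual}, \eqref{E:wj} and \eqref{E:virial-y}.

The first bound in \eqref{E:shift} is Lemma \ref{L:osc}, applied to $\Theta_i-\theta_i$ and $\Theta_j-\theta_j$. For the second, note that $\tv$ and $\tu_x$ cancel when we subtract the time equations in \eqref{E:Theta}:
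\begin{align*}
-\partial_t\xi_{ij}={}&4\partial_x^2(w_j-w_i)+6\partial_x\big[(m_j^2-\kappa_j^2)-(m_i^2-\kappa_i^2)\big]\\
&+4\big[(m_j^3-\kappa_j^3)-(m_i^3-\kappa_i^3)\big]+6\tu(m_j-m_i).
\end{align*}
Let $\chi\in C_c^\infty(B_1(0))$ be nonnegative with integral one, and put $\chi_L=L^{-2}\chi(\cdot/L)$ for $L\geq1$. Moving the derivatives onto $\chi_L$ and using \eqref{E:wj} and \eqref{E:L4},
$$\Big|\frac{d}{dt}\int\chi_L\xi_{ij}\Big|\lesssim L^{-2}\int_{B_L(0)}\big(W+W^3+|\tu|+|\tu|W\big)\lesssim(\delta+\delta^3)L^{-1/2}.$$
By the first bound, $\int\chi_L\xi_{ij}(t)$ differs from $\xi_{ij}(t,0)$ by $O((\delta+\delta^2)L^{1/2})$. Taking $L=\la t\ra$ proves the second bound.

Finally, let $t=0$ and $\delta\leq1$, and put $f_j=\Theta_j-\theta_j-\varphi$. The identity $g=\sum_je^{\Theta_j}$ says that $\sum_jp_j^0e^{f_j}=1$. In particular $e^{f_j(0)}\lesssim1$. By \eqref{E:energy3}, \eqref{E:wj} and Lemma \ref{L:osc}, $f_j=f_j(0)+O(\delta)$ on $B_1(0)$. Therefore
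$$\sum_jp_j^0(X)\,(e^{f_j(0)}-1)=O(\delta)\quad\text{on }B_1(0).$$
The functions $p_j^0$ are linearly independent there, so $e^{f_j(0)}=1+O(\delta)$. As $\xi_{ij}=f_j-f_i$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:asymp}]
We first show that, for large $t$, the set $\Gamma_R(t)$ is covered by finitely many of the half-planes $H_k(t)$, with $k$ independent of $t$. Suppose $|\Theta_j-\Theta_i|\leq R$ at $(t,X)$, and let $k=\frac12(\kappa_i+\kappa_j)$. By \eqref{E:shift},
$$x+2ky=\big(12k^2+(\kappa_j-\kappa_i)^2\big)t+O_R\big((t+|X|)^{1/2}\big),$$
and $(\kappa_j-\kappa_i)^2\geq4\beta$. If $|X|\leq t^{3/2}$, then $X\in H_k(t)$ for large $t$. If $|X|>t^{3/2}$, then $x+2ky=o(|X|)$ and $|y|\gg t$, so $X\in H_{k+1}(t)\cup H_{k-1}(t)$.

It thus suffices to consider a fixed $k$ and sequences $t_n\to+\infty$, $X_n\in H_k(t_n)$. Let $\tu_n$ and $z_n$ be the translates of $\tu(t_n)$ and $w_j(t_n)$ that move $X_n$ to the origin. By \eqref{E:decay}, $\tu_n\to0$ in $L^2_{\rm loc}$. By \eqref{E:wj}, $z_n$ is bounded in $L_y^\infty L_x^2\cap L_y^2\dot H_x^1$, and hence in $L^6$. By \eqref{E:burgers}, $\partial_yz_n$ is locally bounded in $L_y^2H_x^{-1}$. By the Aubin-Lions lemma, every subsequence has a further subsequence that converges in $L^p_{\rm loc}$, $p<6$, to some $z$.

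The limit solves $z_y=z_{xx}+2(\kappa_j+z)z_x$ on the whole plane and lies in $L_y^\infty L_x^2\cap L_y^2\dot H_x^1$. Such solutions of the viscous Burgers equation are smooth, and $\|z(y)\|_{L_x^\infty}$ is nonincreasing in $y$. But $\int_\R\|z\|_{L_x^\infty}^4\,dy<\infty$, as in \eqref{E:L4}. So $z=0$, and the whole sequence $z_n$ tends to zero in $L^p_{\rm loc}$.

Multiplying \eqref{E:burgers} by $\chi^2z_n$, for any $\chi\in C_c^\infty(\R^2)$, gives
$$\int\chi^2(\partial_xz_n)^2\lesssim_\chi\int_{\operatorname{supp}\chi}\big(\tu_n^2+z_n^2+|z_n|^3\big)\to0.$$
By \eqref{E:rep} and \eqref{E:Theta}, both $u-\cQ(\Theta)$ and $\nabla_X(\Theta-\theta)$, at time $t_n$, tend to zero in $L^2(B_R(X_n))$. By the Poincar\'e inequality, so does $\Theta-\theta-c(t_n,X_n)$. Since $\cQ$ is Lipschitz on $\R^M$, the theorem follows.
\end{proof}

\section{The line soliton}
\label{S:line}

In this section we prove Theorem \ref{T:line}. Take $M=2$, $\kappa_2=-\kappa_1=\kappa$ and $\gamma_1=\gamma_2=0$, so that $Q=S(x-4\kappa^2t)$. We use the following result of \cite{MST}. For $s\geq0$ and $\eps_0\in H^s(\R^2)$ there is a solution with $u-Q\in C(\R;H^s)$, and for each $t$ the map $\eps_0\mapsto u(t)-Q(t)$ is continuous on $H^s$.

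Suppose first that $\eps_0\in\cX$. This solution is then the one in Theorem \ref{T:main}. Fix $t$, and write $\sigma=\Theta_2-\Theta_1$, $\xi=\xi_{12}$ and $P=F(\sigma)$. Then $\cQ(\Theta)=8\kappa^2P(1-P)$. Let
$$e(y)=\int F'(\sigma)|\nabla_X\xi|\,dx.$$
By Cauchy-Schwarz, \eqref{E:width} and \eqref{E:main}, we have $\|e\|_{L_y^2}\lesssim\delta+\delta^4$.

By Proposition \ref{P:split}, $P$ is nondecreasing in $x$. So for fixed $y$, $dP=P_x\,dx$ is a probability measure with exponentially small tails. Define
$$x_0(y)=\int x\,dP=\int(\mathbf 1_{x>0}-P)\,dx\,,\qquad P_*=F(2\kappa(x-x_0(y))).$$
Then $S(x-x_0)=8\kappa^2P_*(1-P_*)$. Since $\sigma_y=\xi_y$, we have $|\partial_yx_0|=|\int F'(\sigma)\xi_y\,dx|\leq e(y)$.

To compare $P$ with $P_*$, let $D=\sigma-2\kappa(x-x_0)$. Then $D_x=\xi_x$. Also $\int D\,dP=0$, because $\int\sigma\,dP=\int sF'(s)\,ds=0$. The $L^1$ distance between two distribution functions equals that between their inverses, so
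\begin{align*}
2\kappa\|P-P_*\|_{L_x^1}=\int|D|\,dP&\leq\iint|D(x)-D(x')|\,dP(x)\,dP(x')\\
&\leq2\int P(1-P)|\xi_x|\,dx\leq2e(y).
\end{align*}
Moreover,
$$(P-P_*)_x=2\kappa\big[P(1-P)-P_*(1-P_*)\big]+F'(\sigma)\xi_x,$$
and the bracket is at most $|P-P_*|$ in absolute value. Integrating in $x$ gives $\|P-P_*\|_{L_x^\infty}\lesssim e(y)$. Hence
$$\|\cQ(\Theta)-S(x-x_0)\|_{L_x^2}\lesssim\|P-P_*\|_{L_x^2}\lesssim e(y).$$
Together with \eqref{E:main}, this proves Theorem \ref{T:line} for $\eps_0\in\cX$.

For general $\eps_0\in L^2$, choose $\eps_0^n\in\cX$ converging to $\eps_0$ in $L^2$, and let $u^n$ and $x_0^n$ be the corresponding solutions and shifts at time $t$. Then $u^n-u\to0$ in $L^2$. Both $\|\partial_yx_0^n\|_{L^2}$ and $\|S(x-x_0^n(y))-Q(t)\|_{L^2}$ are bounded. If $|x_0^n(0)|$ tended to infinity along a subsequence, then $|x_0^n|$ would do so locally uniformly in $y$, and the second norm would be unbounded. So a subsequence of $x_0^n$ converges locally uniformly, with derivatives converging weakly in $L^2$. By lower semicontinuity, its limit $x_0$ satisfies the required estimate. \qed

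\end{document}
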